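\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\as}{as}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\K}{\mathbb K}
\newcommand{\cE}{\mathcal E}
\newcommand{\omin}{\otimes_{\min}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{Semi-invertible extensions versus $E$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Manuilov and Thomsen asked whether the Connes--Higson map from the group
$\Ext^{-1/2}(A,B)$ of semi-invertible extensions to $E(SA,B)$ is an
isomorphism for all separable $C^*$-algebras. We show that it is in general
neither injective nor surjective. A single algebra $A$ gives a kernel and a
cokernel of cardinality $2^{\aleph_0}$ for all $B$ with non-zero $K$-theory,
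and there is such an $A$ for every $B$ which is non-zero in $E$-theory. For
fixed $A$ we show that the map is an isomorphism for all $B$ if and only if
$\Ext^{-1/2}(A,-)$ is half-exact, and that this holds when all extensions of
$A$ are semi-invertible.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with how much of the structure of $C^*$-algebra
extensions is seen by $E$-theory. Connes and Higson, \cite{CH}, attach to
every extension of a separable $C^*$-algebra $A$ by a separable $C^*$-algebra
$B$ a class in $E(SA,B)$. To say what one may expect of this invariant we
first review the work of Manuilov and Thomsen, on which we build.

Their idea was to give the asymptotically split extensions the part which the
split ones have in \cite{BDF} and \cite{Ka}. The extensions that become
invertible in this way are called semi-invertible. They form a group
$\Ext^{-1/2}(A,B)$, and there is a homomorphism
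$$
CH:\Ext^{-1/2}(A,B)\to E(SA,B).
$$
When $A$ is a suspension, all extensions are semi-invertible and $CH$ is an
isomorphism, \cite{MT1}. For general $A$, the main theorem of \cite{MT2}
identifies $\Ext^{-1/2}(A,B)$ with a group of homotopy classes of asymptotic
homomorphisms defined on $C(\mathbb T)\otimes A$, in such a way that $CH$
becomes restriction to $SA$. That paper opens and closes with the following
problem.

{\bf Question:} Is $CH$ an isomorphism for all separable $A$ and $B$?

The best positive result known to us is in \cite{MT5}: $CH$ is an isomorphism
when $A$ is homotopy symmetric, or is shape dominated by a nuclear algebra or
by another algebra for which $CH$ is an isomorphism. In the other direction,
\cite{MT3} exhibits an extension which is not semi-invertible, and one which
has no inverse up to homotopy. So the homotopy classes of \emph{all}
extensions need not form a group, and then they cannot agree with $E$-theory.
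This leaves the question open, since $\Ext^{-1/2}(A,B)$ is always a group.
Meanwhile semi-invertibility has been found to be automatic for many
non-nuclear algebras, such as $C_r^*(\mathbb F_n)$, \cite{Th}, \cite{MT4}.
This suggests a second problem.

{\bf Question:} For which $A$ is $CH$ an isomorphism for every $B$? Is it
enough that all extensions of $A$ are semi-invertible?

We answer both questions. The answer to the first is negative, for injectivity
as well as for surjectivity, and for every $B$ which is non-zero in $E$-theory
(Theorem \ref{main}). When $B$ is the algebra of compact operators, both
failures persist for homotopy classes of arbitrary extensions, even after
group completion. As for the second, $CH$ is bijective for all $B$ if and only
if it is injective for all $B$, if and only if $\Ext^{-1/2}(A,-)$ is
half-exact; and automatic semi-invertibility is enough (Theorem
\ref{criterion}). These conditions fail for the reduced $C^*$-algebra of a
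torsion-free cocompact lattice in $Sp(n,1)$, $n\geq2$ (Theorem \ref{lattice}).

The counterexamples start from Wassermann's extension, \cite{W}, and from the
observation in \cite{MT3} that asymptotic homomorphisms annihilate a certain
Kazhdan projection. The use of such projections as obstructions in $K$-theory
goes back to Skandalis, \cite{S}; see also \cite{HLS}. What we add is a way to
impose this constraint on the extensions of a mapping cone without changing
its $KK$-class, and a counting argument which then detects the kernel and the
cokernel.

\section{Extensions and the Connes--Higson map}\label{prelim}

Throughout, $A$, $B$ and $Y$ are separable $C^*$-algebras, $\K$ denotes the
compact operators and $\otimes$ is the \emph{maximal} tensor product. We put
$I=C[0,1]$, $T=C(\mathbb T)$ and $S=C_0(0,1)$, write $IA$, $TA$, $SA$ for the
tensor products with $A$, and set $CA=C_0(0,1]\otimes A$. The mapping cone of
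$f:B\to B'$ is $C_f=\{(b,k)\in B\oplus CB':k(1)=f(b)\}$, and
$\as(B)=C_b([1,\infty),B)/C_0([1,\infty),B)$. Standard facts on $KK$- and
$E$-theory can be found in \cite{B} and \cite{GHT}.

An extension of $A$ by $B$ is a $*$-homomorphism
$\varphi:A\to Q(B)=M(B)/B$. A \emph{path} of extensions is an extension $\Phi$
by $IB$, with values $\Phi_t$, $t\in[0,1]$; its endpoints are
\emph{homotopic}. The class $CH(\varphi)\in E(SA,B)$ is homotopy invariant,
additive and natural for morphisms of extensions. By \cite{DL},
$E(SA,B)=[[SA,B\otimes\K]]$, which is the target used in \cite{MT2}.

Let $B$ be stable. An extension $\varphi$ is \emph{asymptotically split} if
there is an asymptotic homomorphism $\theta_t:A\to M(B)$ with every $\theta_t$
a lift of $\varphi$. It is \emph{semi-invertible} if $\varphi\oplus\psi$ is
asymptotically split for some $\psi$. The group $\Ext^{-1/2}(A,B)$ consists of
the semi-invertible extensions, up to unitary equivalence and addition of
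asymptotically split ones. A non-stable $B$ is replaced by $B\otimes\K$, and
maps into $M(B)$ or $Q(B)$ are then composed with a corner embedding.

An asymptotic homomorphism $\varphi_t:TA\to M(B)$ is \emph{extended} if
$\varphi_t(SA)\subseteq B$ for all $t$, and \emph{constantly extended} if in
addition $\varphi_t$ is independent of $t$ modulo $B$. The homotopy classes of
extended asymptotic homomorphisms form the group $[[TA,SA;B]]$. We use the
following results of \cite{MT2}.

\begin{enumerate}
\item[F1)] $\Ext^{-1/2}$ is a homotopy invariant functor in each variable and
is stable in the second. Two semi-invertible extensions have the same class if
and only if a semi-invertible path joins them (Sections 2 and 3).
\item[F2)] There is a pairing
$KK(B,B')\times\Ext^{-1/2}(A,B)\to\Ext^{-1/2}(A,B')$, $(y,x)\mapsto y\bullet
x$, with $f_*(y\bullet x)=(f_*y)\bullet x$ for $*$-homomorphisms $f$, and
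$1_B\bullet x=x$ (Section 3; for the last identity take the pair $(\id,0)$ in
the definition of the pairing).
\item[F3)] There is an isomorphism $\Ext^{-1/2}(A,B)\cong[[TA,SA;B]]$ which
turns $CH$ into restriction to $SA$, and every class has a constantly extended
representative (Theorems 6.1 and 4.1). By its construction the isomorphism is
natural for surjections in the second variable.
\end{enumerate}

\section{Half-exactness of $\Ext^{-1/2}$}\label{positive}

In this section $A$ is fixed and $\cE(B)=\Ext^{-1/2}(A,B)$. The canonical
$*$-homomorphism $TA\to M(SA)$ defines by F3) an element $c\in\cE(SA)$ with
$CH(c)=1_{SA}$.

\begin{lem}\label{pairing}
$CH(y\bullet x)=y\circ CH(x)$ for $x\in\cE(B)$ and $y\in KK(B,B')$.
\end{lem}
\begin{proof}
We may assume that $B'$ is stable. By \cite{C2} there is a $*$-homomorphism
$g:qB\to B$, with an inverse $z\in KK(B,qB)$, such that $y=f_*z$ for some
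$*$-homomorphism $f:qB\to B'$. By F2) we have $g_*(z\bullet x)=x$, and hence
$CH(z\bullet x)=z\circ CH(x)$. Now apply $f_*$.
\end{proof}

We shall use a universal extension, in the spirit of \cite{C3} and \cite{HT}.
Let $F$ be the universal $C^*$-algebra generated by contractions $x_i,x_i'$,
$i\in\mathbb N$. It is contractible, and it is projective because contractions
lift. Let $\tau:F\to A$ send the $x_i$ to a dense sequence in the unit ball
and the $x_i'$ to $0$. Put $J=\ker\tau$, and let $u$ be the resulting
extension of $A$ by $J$. Then $CH(u)\in E(SA,J)$ is invertible.

\begin{lem}\label{LP}
The canonical map $KK(J,B)\to E(J,B)$ is bijective for all $B$.
\end{lem}
\begin{proof}
A separable projective $C^*$-algebra has the lifting property for completely
positive contractions, cf. \cite[Corollary 2.9]{Co}. This property passes to
tensor products with separable nuclear algebras, \cite{Ki}. It also passes to
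ideals, by cutting down with an approximate unit and using Arveson's theorem
that liftable maps form a point-norm closed set. So $SJ$ has it, and every
asymptotic homomorphism defined on $SJ$ is asymptotically equal to one
consisting of completely positive contractions. This applies to homotopies as
well. Hence $[[SJ,SB\otimes\K]]$ agrees with its completely positive version,
which is $KK(J,B)$ by \cite{HT}.
\end{proof}

\begin{lem}\label{puppe}
Assume that $CH$ is injective on $\cE(B)$ for all $B$. If a $*$-homomorphism
$f:B\to B'$ is an $E$-equivalence, then $f_*:\cE(B)\to\cE(B')$ is onto.
\end{lem}
\begin{proof}
We show first that $\cE(C_g)\to\cE(B_1)\to\cE(B_2)$ is exact for every
$g:B_1\to B_2$. By passing to the mapping cylinder and stabilizing, we may
assume that $g$ is a surjection of stable algebras. Use the picture F3). Let
$\varphi:TA\to M(B_1)$ be extended, and let $\Phi:TA\to M(IB_2)$ be an
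extended homotopy from $0$ to the image of $\varphi$. Each pair
$(\varphi_t(a),\Phi_t(a))$ is a multiplier of $C_g$, and lies in $C_g$ when
$a\in SA$. So $(\varphi,\Phi)$ defines a preimage of $[\varphi]$ in $\cE(C_g)$.

As for any homotopy functor, iteration gives the Puppe sequence. In particular
$\cE(S^2B)\to\cE(S^2B')\to\cE(C_{Sf})$ is exact. The last group embeds in
$E(SA,C_{Sf})=0$, so $(S^2f)_*$ is onto. Let $b_B\in KK(B,S^2B)$ be the Bott
element. Given $x\in\cE(B')$, write $b_{B'}\bullet x=(S^2f)_*x'$. By Lemma
\ref{pairing}, $f_*(b_B^{-1}\bullet x')$ and $x$ have the same image under
$CH$, so they are equal.
\end{proof}

\begin{thm}\label{criterion}
Consider the following conditions on a separable $C^*$-algebra $A$.
\begin{enumerate}
\item[a)] Every extension of $A$ by a separable stable $C^*$-algebra is
semi-invertible.
\item[b)] $CH:\Ext^{-1/2}(A,B)\to E(SA,B)$ is bijective for all separable $B$.
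\item[c)] $CH$ is injective for all separable $B$.
\item[d)] The functor $\Ext^{-1/2}(A,-)$ is half-exact.
\end{enumerate}
Then b), c) and d) are equivalent, and they follow from a).
\end{thm}
\begin{proof}
a) $\Rightarrow$ b). As $u$ is semi-invertible we can define
$\Theta:KK(J,B)\to\cE(B)$ by $\Theta(y)=y\bullet[u]$. By Lemmas \ref{pairing}
and \ref{LP}, $CH\circ\Theta$ is bijective. It remains to see that $\Theta$ is
onto. Given an extension $\varphi$ of $A$ by $B$, map $F$ to its middle
algebra by sending $x_i$ to a contractive lift of $\tau(x_i)$ and the $x_i'$
to a dense sequence in the unit ball of $B$. This map restricts to a
surjection $f:J\to B$, and $[\varphi]=f_*[u]=\Theta([f])$.

b) $\Rightarrow$ d) holds because $E$-theory is half-exact.

d) $\Rightarrow$ c). By F1) and the universal property of $E$-theory, $\cE$ is
a functor on the $E$-theory category. We show that $x=CH(x)_*(c)$ for every
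$x\in\cE(B)$. Let $B$ be stable, and represent $x$ by a constantly extended
$\varphi:TA\to M(B)$. Then $\varphi$ defines a $*$-homomorphism into
$C_b([1,\infty),M(B))/C_0([1,\infty),B)$, and we form the pull-back
$$
\mathcal T=\{(a,k)\in TA\oplus C_b([1,\infty),M(B)):\
k-\varphi(a)\in C_0([1,\infty),B)\}.
$$
Let $\mathcal S\subseteq\mathcal T$ be the ideal where $a\in SA$. We have
surjections $p_1:\mathcal S\to SA$ and $p_2:\mathcal S\to B$, given by
$p_1(a,k)=a$ and $p_2(a,k)=k(1)$. The kernel of $p_1$ is contractible, so
$p_1$ is an $E$-equivalence. The formula
$$
\tilde\varphi_t(a)=\bigl(a,\ s\mapsto\varphi_{\max\{s,t\}}(a)\bigr)
$$
defines an asymptotic homomorphism $TA\to\mathcal T$ taking $SA$ into
$\mathcal S$. Composing with $\mathcal T\to M(\mathcal S)$ we obtain
$\tilde x\in\cE(\mathcal S)$ with ${p_1}_*\tilde x=c$ and
${p_2}_*\tilde x=x$. Put $\eta=[p_2]\circ[p_1]^{-1}\in E(SA,B)$. Then
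$x=\eta_*(c)$, and $CH(x)=\eta\circ CH(c)=\eta$.

c) $\Rightarrow$ b). The inclusions $i:SA\to C_\tau$ and $j:J\to C_\tau$ are
$E$-equivalences, since the quotients $F$ and $CA$ are contractible. By Lemma
\ref{puppe} there is $x\in\cE(J)$ with $j_*x=i_*c$. Then $CH(x)$ is
invertible. By Lemmas \ref{pairing} and \ref{LP}, the elements
$CH(y\bullet x)$, $y\in KK(J,B)$, exhaust $E(SA,B)$.
\end{proof}

A related comparison with $E$-theory by way of exactness, for a different
functor, is made in \cite{Bu}. We shall see in Section \ref{sharp} that b)
does not imply a), and that surjectivity cannot replace injectivity in c).

\section{Kazhdan projections}\label{kazhdan}

Let $D$ be a separable unital $C^*$-algebra with a separating sequence of
unital representations $\kappa_n:D\to M_{d_n}$. The images of $Q(B)$ and $D$
in $Q(B\omin D)$ commute. So every extension $\varphi:A\to Q(B)$ gives a
$*$-homomorphism
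$$
\varphi^D:A\otimes D\to (M(B)\omin D)/(B\omin D)\subseteq Q(B\omin D).
$$
The next lemma is an abstract form of the argument of \cite{MT3}.

\begin{lem}\label{rigid}
Let $p\in A\otimes D$ be a projection with $(\id\otimes\kappa_n)(p)=0$ for all
$n$. Then $\varphi^D(p)=0$ for every semi-invertible extension $\varphi$ of
$A$.
\end{lem}
\begin{proof}
After adding an extension we may assume that $\varphi$ has an asymptotic
splitting $\theta$. There is a $*$-homomorphism
$\Theta:A\otimes D\to\as(M(B)\omin D)$ sending $a\otimes d$ to the class of
$t\mapsto\theta_t(a)\otimes d$. Represent $\Theta(p)$ by a continuous path
$p_t$ which consists of projections for $t\geq t_0$. For each $n$ the path
$(\id\otimes\kappa_n)(p_t)$ tends to $0$. Being a continuous path of
projections, it vanishes on all of $[t_0,\infty)$. The maps
$\id\otimes\kappa_n$ separate $M(B)\omin D$, so $\Theta(p)=0$. Modulo
$B\omin D$, the map $\Theta$ is constantly equal to $\varphi^D$.
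\end{proof}

From now until Section \ref{sharp} ends we make the following choice, cf.
\cite{W}. Let $G=SL_3(\mathbb Z)$, with a finite symmetric generating set
$\Sigma$. By property (T) there is $\delta\in(0,1)$ such that
$|\Sigma|^{-1}\sum_{g\in\Sigma}g\in C^*(G)$ has no spectrum in $(1-\delta,1)$.
Its spectral projection at $1$ is the Kazhdan projection, which in every
representation projects onto the invariant vectors.

Let $\pi_n$ be the representation of $G$ on the functions of mean zero on the
projective plane over $\mathbb F_\ell$, where $\ell$ is the $n$-th prime. The
action is doubly transitive, so $\pi_n$ is irreducible, of dimension
$d_n=\ell^2+\ell$. We realize it by real orthogonal matrices. Put
$$
\pi=\bigoplus_n\pi_n,\qquad N=\bigoplus_nM_{d_n},\qquad
D=C^*(\pi(G))+N\subseteq\prod_nM_{d_n},\qquad W=D/N .
$$
Let $\kappa_n$ be the coordinate maps and $\omega:D\to W$ the quotient map.
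Let $P\in D\otimes D$ be the image of the Kazhdan projection under
$\pi\otimes\pi$. By Schur's lemma, $(\kappa_m\otimes\kappa_n)(P)$ has rank one
if $m=n$ and is zero otherwise. Thus
\begin{equation}\label{schur}
P_n:=(\id\otimes\kappa_n)(P)\ \text{ is a rank one projection in }\
M_{d_n}\otimes M_{d_n}\subseteq N\otimes M_{d_n}.
\end{equation}
We permute tensor factors without comment, and set
$$
V=W\otimes\mathcal O_2,\qquad P_W=(\omega\otimes\id)(P)\in W\otimes D,\qquad
P_V=P_W\otimes1_{\mathcal O_2}\in V\otimes D .
$$
By (\ref{schur}), Lemma \ref{rigid} applies to $P_V$. For extensions by $\K$
the Cuntz algebra makes semi-invertibility unnecessary. The proof rests on a
dimension estimate of the kind used in \cite{W} and \cite{MT3}.

\begin{lem}\label{finite}
Let $B=C(\Omega)\otimes\K$ with $\Omega$ a compact metric space. Then
$\varphi^D(P_V)=0$ for every extension $\varphi$ of $V$ by $B$.
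\end{lem}
\begin{proof}
Choose contractions $a_g\in M(B)$ lifting $\varphi(\omega(\pi(g))\otimes1)$,
and a continuous $f:[-1,1]\to[0,1]$ with $f(1)=1$ which vanishes on
$[-1,1-\delta/8]$. Put
$$
y=\operatorname{Re}\frac1{|\Sigma|}\sum_{g\in\Sigma}a_g\otimes\pi(g)\in
M(B)\omin D,\qquad z=f(y),\qquad z_n=(\id\otimes\kappa_n)(z).
$$
Then $z$ lifts $\varphi^D(P_V)$, and $z_n\in B\otimes M_{d_n}$ by
(\ref{schur}). Let $r\in\K=\K(H)$ be a projection of rank $k$. We claim that
\begin{equation}\label{ghost}
\|(r\otimes1)z_nb\|\leq\Bigl(\tfrac12+\sqrt{k/d_n}\Bigr)\|z_nb\|,\qquad
b\in M(B)\otimes M_{d_n}.
\end{equation}

To see this, evaluate at a point of $\Omega$, and identify
$H\otimes\mathbb C^{d_n}$ with the Hilbert--Schmidt operators
$\mathbb C^{d_n}\to H$. Then $a_g\otimes\pi_n(g)$ acts by
$\zeta\mapsto a_g\zeta\pi_n(g)^*$. Let $\zeta=v|\zeta|$ be a unit vector in
the range of $z_n$. The sesquilinear form
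$(a,a')\mapsto\Tr(|\zeta|a|\zeta|a'^*)$ on $M_{d_n}$ is positive, and is
bounded by $1$ on contractions. By the choice of $f$ and the Cauchy--Schwarz
inequality,
\begin{align*}
1-\frac\delta8&\leq\frac1{|\Sigma|}\sum_{g\in\Sigma}
\bigl|\Tr(|\zeta|\,v^*a_gv\,|\zeta|\,\pi_n(g)^*)\bigr|\\
&\leq\Bigl(\frac1{|\Sigma|}\sum_{g\in\Sigma}
\Tr(|\zeta|\,\pi_n(g)\,|\zeta|\,\pi_n(g)^*)\Bigr)^{1/2}.
\end{align*}
Write $|\zeta|=\gamma1+\eta$ with $\Tr\eta=0$, so that
$|\gamma|\leq d_n^{-1/2}$. Only the scalars are invariant under conjugation by
$\pi_n$, so the spectral gap gives
$1-\delta\|\eta\|_2^2\geq(1-\delta/8)^2\geq1-\delta/4$. Thus
$\|\eta\|_2\leq\frac12$, and
$\|r\zeta\|_2\leq|\gamma|\,\|rv\|_2+\|\eta\|_2\leq\sqrt{k/d_n}+\frac12$. This
proves (\ref{ghost}).

Let $\mathcal M=(M(B)\omin D)/(M(B)\otimes N)$, where the norm is the upper
limit of the norms of the coordinates. Let $\dot z$ and $\mathcal B$ be the
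images of $z$ and $B\omin D$ in $\mathcal M$. The elements $r\otimes1$ give an
approximate unit for the ideal $\mathcal B$, so (\ref{ghost}) implies
$\dot z\mathcal M\cap\mathcal B=0$. Since $\dot z(1-\dot z)\in\mathcal B$, it
follows that $\dot z$ is a projection. It also follows that
$\dot z\mathcal M\dot z$ is isomorphic to the corresponding corner of
$\mathcal M/\mathcal B$. The map $o\mapsto\varphi^D(P_W\otimes o)$ induces a
unital $*$-homomorphism from $\mathcal O_2$ into this corner.

On the other hand, there are projections $p_n\in B\otimes M_{d_n}$ with
$\|p_n-z_n\|\to0$. The algebras $B_n=p_n(B\otimes M_{d_n})p_n$ are finite.
Hence so is $\prod B_n/\bigoplus B_n$, and $\dot z\mathcal M\dot z$ embeds
unitally in it. Therefore $\dot z=0$. This means that $z\in B\otimes N$, so
$\varphi^D(P_V)=0$.
\end{proof}

\section{Tame extensions}

\subsection{The enlargement}

Let $X$ be a separable $C^*$-algebra with a distinguished ideal of the form
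$L=W\otimes L_0$. We call an extension $\varphi$ of $X$ \emph{tame} when
$\varphi^D$ vanishes on $P_W\otimes L_0\subseteq L\otimes D$.

Let $\K=\K(\mathbb C\oplus\ell^2)$, let $e$ be the projection onto
$\mathbb C$, and represent $\mathcal O_2$ unitally on $\ell^2$. Put
$$
X'=X\otimes e+L\otimes\K\subseteq X\otimes\K .
$$
The projection $1-e$ is a multiplier of $X'$, with corner
$L\otimes\K(\ell^2)$. The algebra $V=W\otimes\mathcal O_2$ acts by multipliers
on this corner, which gives a $*$-homomorphism $V\to(1-e)M(X')(1-e)$. Let
$$
0\to X'\to\widehat X\to V\to0
$$
be the corresponding split extension. We regard $V$ and $X=X\otimes e$ as
subalgebras of $\widehat X$.

\begin{lem}\label{hat}
\begin{enumerate}
\item[1)] The inclusion $X\subseteq\widehat X$ is a $KK$-equivalence.
\item[2)] Every $*$-homomorphism on $X$ which vanishes on $L$ extends to
$\widehat X$.
\item[3)] Let $\varphi$ be an extension of $\widehat X$ by $B$. If $\varphi$
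is semi-invertible, or if $B$ is $\K$ or $I\K$, then $\varphi|_X$ is tame.
\end{enumerate}
\end{lem}
\begin{proof}
1) $X$ is a full corner of $X'$, and $V$ is $KK$-contractible because
$\mathcal O_2$ is.

2) The quotient of $\widehat X$ by the ideal $L\otimes\K$ is $(X/L)\oplus V$.

3) By Lemma \ref{rigid} or Lemma \ref{finite}, the ideal $\ker\varphi^D$
contains $P_V$. Choose $v\in\K$ with $v^*v=e$ and $vv^*\leq1-e$. For
$l,l'\in L_0$ we have
$$
P_W\otimes ll'\otimes e=(1_{W\otimes D}\otimes l\otimes v^*)\,P_V\,
(1_{W\otimes D}\otimes l'\otimes v),
$$
so this element lies in $\ker\varphi^D$ as well.
\end{proof}

\subsection{The mapping cone}

Let $R=C_\omega=\{(d,k)\in D\oplus CW:k(1)=\omega(d)\}$. It contains $N$ and
$SW$ as ideals. The distinguished ideal of $R\otimes Y$ will be
$SW\otimes Y$.

A rank one projection in $M_{d_n}$ gives a $*$-homomorphism
$e_n:Y\to N\otimes Y\subseteq R\otimes Y$. Put $\mu(x)=(e_n^*x)_n$. Since
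$R/N=CW$ is contractible and $E$-theory is countably additive in the first
variable, \cite[Proposition 7.1]{GHT}, we get isomorphisms
\begin{equation}\label{mu}
\mu:\ E(S(R\otimes Y),B)\cong E(S(N\otimes Y),B)\cong\prod_nE(SY,B).
\end{equation}
Let $\Lambda(Y,B)$ be the range of the homomorphism
$$
E(SY,B\omin D)\to\prod_nE(SY,B\otimes M_{d_n})=\prod_nE(SY,B)
$$
induced by the maps $\id\otimes\kappa_n$.

\begin{lem}\label{first}
If $\varphi$ is a tame extension of $R\otimes Y$ by $B$, then
$\mu(CH(\varphi))\in\Lambda(Y,B)$.
\end{lem}
\begin{proof}
Consider $CD\to R$, $k\mapsto(k(1),\omega\circ k)$. Let $h\in R\otimes D$ be
the image of the element $s\mapsto sP$ of $CD\otimes D$. Then $h$ is
self-adjoint, and by (\ref{schur}),
$$
h-h^2=(s-s^2)\otimes P_W\in SW\otimes D,\qquad
(\id\otimes\kappa_n)(h)=P_n\in N\otimes M_{d_n}.
$$
By the first identity and tameness, $\varphi^\sharp(y)=\varphi^D(h\otimes y)$
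defines a $*$-homomorphism $Y\to Q(B\omin D)$. By the second, its image under
the surjection $\id\otimes\kappa_n$ is the extension
$y\mapsto(\varphi\otimes\id_{M_{d_n}})(P_n\otimes y)$. Since $P_n$ has rank
one, the class of the latter is $e_n^*CH(\varphi)$. So $\mu(CH(\varphi))$ is
the image of $CH(\varphi^\sharp)$.
\end{proof}

\subsection{Paths and loops}

Let $Z=\{k\in CR:k(1)\in N\}$. It is an extension of $SCW$ by $CN$, and both
are contractible. Hence
\begin{equation}\label{Zzero}
Z\otimes Y\ \text{ is zero in $E$-theory.}
\end{equation}
Evaluation at $1$ gives $\ev_1:Z\otimes Y\to N\otimes Y$, with kernel
$SR\otimes Y=R\otimes SY$. The distinguished ideal of $Z\otimes Y$ will be
that of $R\otimes SY$, namely $S^2W\otimes Y$.

Multipliers of $IB$ are bounded strictly continuous functions, and their
values at the endpoints can be changed by arbitrary elements of $B$ without
affecting the class in $Q(IB)$. It follows that paths of extensions can be
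concatenated. It also follows that a \emph{loop}, that is a path with
$\Phi_0=\Phi_1$, is the same as an extension by $TB$.

Let $\beta\in E(T,S)$ be the element which is the identity on $S$ and zero on
the constants. For a loop $\Phi$ of extensions of $SY$ by $B$, let $w(\Phi)$
be the image of $CH(\Phi)$ under
\begin{equation}\label{wind}
E(S^2Y,TB)\xrightarrow{\ \beta\otimes1_B\ }E(S^2Y,SB)\cong E(SY,B).
\end{equation}
Then $w$ is invariant under homotopy of loops, is additive for direct sums and
vanishes on constant loops. It is additive for concatenation too, because in
the $K$-homology of $\mathbb T\vee\mathbb T$ the class of the concatenated
loop is the sum of the classes of the two circles. If $\psi$ is an extension
of $Y$, the loop $r\mapsto\psi\circ\ev_r$ is the suspension of $\psi$, viewed
as an extension by $TB\supseteq SB$. So its invariant is $\pm CH(\psi)$, with
a universal sign.

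\begin{lem}\label{second}
Let $B$ be stable, let $\psi_0,\psi_1$ be extensions of $N\otimes Y$ by $B$,
and let $\chi$ be an extension of $Z\otimes Y$ by $B$. Assume that there is a
tame extension $\Phi$ of $Z\otimes Y$ by $IB$ with
$\Phi_i=(\psi_i\circ\ev_1)\oplus\chi$ for $i=0,1$. Then
$$
\mu(CH(\psi_1))-\mu(CH(\psi_0))\in\Lambda(Y,B).
$$
\end{lem}
\begin{proof}
The restriction $\Phi'$ of $\Phi$ to $\ker\ev_1=R\otimes SY$ is a loop. It is
tame as an extension by $TB$, since $Q(TB\omin D)\subseteq Q(IB\omin D)$. By
Lemma \ref{first}, $\mu(CH(\Phi'))\in\Lambda(SY,TB)$. The map (\ref{wind}) is
natural in $B$, so it takes $\Lambda(SY,TB)$ into $\Lambda(Y,B)$. Thus
$$
\bigl(w(\Phi'\circ Se_n)\bigr)_n\in\Lambda(Y,B).
$$

To compute this sequence, consider $Ce_n:CY\to CN\otimes Y\subseteq
Z\otimes Y$, and define $c_r:SY\to CY$ by $c_r(k)(s)=k(rs)$, $r\in[0,1]$. Then
$$
\Psi_{r,t}=\Phi_t\circ Ce_n\circ c_r
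$$
is an extension of $SY$ by $C([0,1]^2)\otimes B$. On the side $r=1$ of the
square it is the loop $\Phi'\circ Se_n$, and on the side $r=0$ it vanishes. On
the side $t=i$ it is
$$
r\mapsto(\psi_i\circ e_n\circ\ev_r)\oplus(\chi\circ Ce_n\circ c_r).
$$
The loop $\Phi'\circ Se_n$ is homotopic to the loop along the other three
sides, and that loop is a direct sum of two loops. The first runs through the
suspension of $\psi_0\circ e_n$ backwards and then through that of
$\psi_1\circ e_n$. The second runs back and forth along one path, and so
contributes zero. Hence
$w(\Phi'\circ Se_n)=\pm e_n^*(CH(\psi_1)-CH(\psi_0))$, with a sign independent
of $n$.
\end{proof}

\subsection{Counting}

For $\xi\in E(SY,B)$ and $\Delta\subseteq\mathbb N$, let $\xi_\Delta$ be the
sequence which is $\xi$ on $\Delta$ and $0$ elsewhere.

\begin{lem}\label{count}
Assume either that $Y=T$ and $K_*(B)\neq0$, or that $Y=SB$ and $E(B,B)\neq0$.
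Then there is an element $\xi$ in the range of $KK^1(Y,B)\to E(SY,B)$ such
that the sequences $\xi_\Delta$ represent $2^{\aleph_0}$ different cosets of
$\Lambda(Y,B)$.
\end{lem}
\begin{proof}
For $\xi\neq0$, the support of $\xi_\Delta-\xi_{\Delta'}$ is the symmetric
difference of $\Delta$ and $\Delta'$. It suffices therefore to find $\xi\neq0$
such that the sequences in $\Lambda(Y,B)$ with entries in $\{0,\pm\xi\}$ have
only countably many supports. For then each coset contains $\xi_\Delta$ for
only countably many $\Delta$.

In the first case $KK^1(T,-)=E(ST,-)=K_0\oplus K_1$. Since $B\omin D$ is
separable, $\Lambda(T,B)$ is countable, and any $\xi\neq0$ will do.

In the second case let $\xi\in E(S^2B,B)$ be the inverse of the Bott element.
Put $U=S^2Y\otimes\K$, so that $E(SY,B')=[[U,SB'\otimes\K]]$. We use the
topology of Carri\'on and Schafhauser, \cite[Definition 2.3]{CS}, which is
induced by the maps $\alpha^*$ for semiprojective $*$-homomorphisms
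$\alpha:U_0\to U$ with $U_0$ separable. They show that the product is
continuous, and that two algebras are $E$-equivalent if they are equivalent
after dividing out the closure of zero. If $\xi$ were in the closure of zero,
then so would be $1_B=\xi\circ\xi^{-1}$, and $E(B,B)$ would vanish. Hence
$\alpha^*(\pm\xi)\neq0$ for some such $\alpha$.

For separable $B'$ the range of $\alpha^*$ on $[[U,B']]$ is countable. Indeed,
$\alpha$ is a composition of two semiprojective maps $U_0\to U_1\to U$. On
$U_1$ every class is represented by a $*$-homomorphism, and sufficiently close
$*$-homomorphisms on $U_1$ become homotopic on $U_0$; see Lemma 1.2, Lemma 2.2
and Corollary 1.8 of \cite{CS}. As $\Hom(U_1,B')$ is separable, the claim
follows.

Now suppose that $x\in E(SY,B\omin D)$ is mapped to a sequence with entries in
$\{0,\pm\xi\}$. Its support is $\{n:(\id\otimes\kappa_n)_*\alpha^*x\neq0\}$,
and this depends only on $\alpha^*x$.
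\end{proof}

\section{The kernel and the cokernel}

We can now prove the main result. For a separable $C^*$-algebra $Y$ put
$$
A_Y=\widehat{R\otimes Y}\oplus\widehat{Z\otimes Y}.
$$

\begin{thm}\label{main}
In each of the following cases, both the kernel and the cokernel of the
Connes--Higson map have cardinality $2^{\aleph_0}$.
\begin{enumerate}
\item[1)] $CH:\Ext^{-1/2}(A_T,B)\to E(SA_T,B)$, for every separable $B$ with
$K_*(B)\neq0$.
\item[2)] $CH:\Ext^{-1/2}(A_{SB},B)\to E(SA_{SB},B)$, for every separable $B$
with $E(B,B)\neq0$.
\item[3)] The map to $E(SA_T,\K)$ from the Grothendieck group of the homotopy
classes of all extensions of $A_T$ by $\K$.
\end{enumerate}
In each case the kernel contains $2^{\aleph_0}$ classes of invertible
extensions.
\end{thm}

We treat the three cases together. We may assume that $B$ is stable, and we
take $Y$ and $\xi$ from Lemma \ref{count}. By separability, all the groups
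have cardinality at most $2^{\aleph_0}$. The two summands of $A_Y$ are
retracts of it and $CH$ is natural. So it suffices to bound from below the
cokernel for the first summand and the kernel for the second.

\subsection{$CH$ is not surjective}

By Lemma \ref{hat} 1) and (\ref{mu}), restriction to $R\otimes Y$ followed by
$\mu$ is an isomorphism
$$
E\bigl(S(\widehat{R\otimes Y}),B\bigr)\cong\prod_nE(SY,B).
$$
By Lemma \ref{hat} 3) and Lemma \ref{first}, it takes the range of $CH$ into
the subgroup $\Lambda(Y,B)$. By Lemma \ref{count} this subgroup has index at
least $2^{\aleph_0}$.

\subsection{$CH$ is not injective}

$KK$-theory is countably additive in the first variable,
\cite[Theorem 19.7.1]{B}, and $KK^1$ is the group of invertible extensions,
\cite{Ka}. So for each $\Delta\subseteq\mathbb N$ there is an invertible
extension $\psi_\Delta$ of $N\otimes Y$ by $B$ with
$\mu(CH(\psi_\Delta))=\xi_\Delta$. By Lemma \ref{hat} 2), $\ev_1$ extends to a
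$*$-homomorphism $\widehat{\ev}_1:\widehat{Z\otimes Y}\to N\otimes Y$. Put
$$
\varphi_\Delta=\psi_\Delta\circ\widehat{\ev}_1 .
$$
These extensions are invertible, and $CH(\varphi_\Delta)=0$ by (\ref{Zzero})
and Lemma \ref{hat} 1).

Suppose that $\varphi_\Delta$ and $\varphi_{\Delta'}$ have the same class.
Then there is a path from $\varphi_\Delta\oplus\chi$ to
$\varphi_{\Delta'}\oplus\chi$ for some $\chi$. In cases 1) and 2) we can by
F1) take $\chi=0$ and the path semi-invertible. In case 3) the path is an
extension by $I\K$. Either way its restriction to $Z\otimes Y$ is tame by
Lemma \ref{hat} 3), and Lemma \ref{second} gives
$\xi_\Delta-\xi_{\Delta'}\in\Lambda(Y,B)$. By Lemma \ref{count} the
$\varphi_\Delta$ represent $2^{\aleph_0}$ different classes. This completes
the proof of Theorem \ref{main}. \qed

\subsection{Two examples concerning Theorem \ref{criterion}}\label{sharp}

\emph{Surjectivity for all $B$ does not imply injectivity.} Let
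$X=CR\otimes S$, with the same distinguished ideal as its subalgebra
$Z\otimes S$. As $X$ is contractible, $\widehat X$ is $KK$-contractible. In
particular it satisfies the UCT, and $CH$ is onto for all $B$. By \cite{MT1},
every element of $E(S(R\otimes S),\K)\cong\prod_n\mathbb Z$ is the class of a
semi-invertible extension of $R\otimes S$. Pull these back along an extension
of $\ev_1:X\to R\otimes S$ to $\widehat X$. By F1) and Lemmas \ref{hat} and
\ref{second}, two of them can have the same class only if the sequences agree
modulo the countable group $\Lambda(S,\K)$. So
$\Ext^{-1/2}(\widehat X,\K)$ has cardinality $2^{\aleph_0}$.

\emph{Condition b) does not imply a).} Consider $V=W\otimes\mathcal O_2$. The
identity of $\mathcal O_2$ is homotopic to $o\mapsto s_1os_1^*+s_2os_2^*$,
\cite{C1}. Hence $\id_V$ and $\id_V\oplus\id_V$, padded with zeros, are
homotopic as maps into $M_4(V)$. By F1), $x=2x$ for all
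$x\in\Ext^{-1/2}(V,B)$. Thus $\Ext^{-1/2}(V,B)=0=E(SV,B)$ for all $B$. Now let
$\varphi$ be the extension
$$
0\to N\otimes\mathcal O_2\to D\otimes\mathcal O_2\to V\to0 .
$$
Then $\varphi^D(P_V)$ is the class of $P\otimes1$. It is non-zero, since
$(\kappa_n\otimes\id)(P)\neq0$ for all $n$. By Lemma \ref{rigid}, $\varphi$ is
not semi-invertible.

\subsection{Lattices in $Sp(n,1)$}

The algebras $A_Y$ were built for the purpose. If $B$ is allowed to vary, $CH$
fails already for familiar simple exact algebras. We adapt the argument by
which Skandalis showed that they are not $K$-nuclear, \cite{S}.

\begin{thm}\label{lattice}
Let $\Gamma$ be a torsion-free cocompact lattice in $Sp(n,1)$, $n\geq2$, and
let $A=C_r^*(\Gamma)$. Then $CH$ fails to be surjective for some separable
$B$, and fails to be injective for some separable $B$.
\end{thm}
\begin{proof}
Let $F$, $J$ and $u$ be as in Section \ref{positive}. By Theorem
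\ref{criterion} it suffices to show that $CH(u)$ is not the class of a
semi-invertible extension.

The group $\Gamma$ is hyperbolic, residually finite and ICC, and it has
property (T). Choose decreasing normal subgroups $\Gamma_k$ of finite index
with trivial intersection. Let $\lambda_k$ be the representation of $\Gamma$
on $\ell^2(\Gamma/\Gamma_k)$, and let $\lambda,\rho$ be the left and right
regular representations. In this proof $D$ is the $C^*$-algebra generated by
$\sigma=\bigoplus_k\lambda_k$, and $p\in A\otimes D$ is the image of the
Kazhdan projection under $\lambda\otimes\sigma$.

For an extension $\varphi$ of $A$ by $B$, let
$\partial_\varphi\in K_1(B\omin D)$ be the image of $[\varphi^D(p)]$ under the
boundary map. It is obtained by applying $CH(\varphi)\otimes1_D$ to $[p]$ and
passing from $B\otimes D$ to $B\omin D$, so it depends only on $CH(\varphi)$.
Since $\lambda\otimes\lambda_k$ has no invariant vectors, Lemma \ref{rigid}
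gives $\partial_\varphi=0$ when $\varphi$ is semi-invertible. We must show
that $\partial_u\neq0$. As $F$ is contractible, this means that the image of
$p$ has non-zero class in $K_0$ of
$$
\mathcal A=(F\omin D)/(J\omin D).
$$

The normalized diagonal vector for $\lambda_k\otimes\lambda_k$ defines a state
on $C^*(\Gamma)\omin D$. Its value at $g\otimes\sigma(g')$ is $1$ if
$g\Gamma_k=g'\Gamma_k$, and $0$ otherwise. These states converge, and the GNS
representation of the limit is $g\otimes\sigma(g')\mapsto\lambda(g)\rho(g')$.
Lifting $\tau$ to a $*$-homomorphism $F\to C^*(\Gamma)$, we obtain a
$*$-homomorphism $\mathcal A\to C^*(\lambda,\rho)$. It takes the image of $p$
to the projection onto the conjugation invariant vectors in $\ell^2(\Gamma)$,
which has rank one.

By \cite{S} there is an exact sequence
$$
0\to\K(\ell^2(\Gamma))\to C^*(\lambda,\rho)\to C_r^*(\Gamma\times\Gamma)\to0 .
$$
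Hyperbolic groups satisfy the Baum--Connes conjecture with coefficients,
\cite{L}, and this passes to direct products, \cite{CE}. Hence
$K_1(C^*(\Gamma\times\Gamma))\to K_1(C_r^*(\Gamma\times\Gamma))$ is onto. This
map factors through $K_1(C^*(\lambda,\rho))$, so the index map of the sequence
vanishes. Therefore a rank one projection has non-zero class in
$K_0(C^*(\lambda,\rho))$, and $\partial_u\neq0$.
\end{proof}

\section{Conclusion}

By Theorem \ref{main} and F3), the restriction map $[[TA,SA;B]]\to[[SA,B]]$ is
in general neither injective nor surjective. So the description of
$\Ext^{-1/2}$ in \cite{MT2} cannot be reduced to $E$-theory. For fixed $B$,
the map $CH$ is surjective for all $A$ exactly when $E(B,B)=0$, and it is
injective for all $A$ exactly when both of its sides vanish identically. For
fixed $A$, Theorem \ref{criterion} shows that lack of half-exactness is the
only obstruction. We have not decided whether $CH$ can fail to be an
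isomorphism when $A$ is exact and at the same time $B=\K$.

\end{document}
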